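\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\End}{\mathrm{End}}\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\cInd}{\mathrm{cInd}}
\newcommand{\Rep}{\mathrm{Rep}}\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Sht}{\mathrm{Sht}}\newcommand{\Spd}{\mathrm{Spd}\,}
\newcommand{\Spec}{\mathrm{Spec}\,}\newcommand{\tr}{\mathrm{tr}}
\newcommand{\br}{\mathrm{br}}\newcommand{\ad}{\mathrm{ad}}
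\newcommand{\scn}{\mathrm{sc}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qlbar}{\overline{\Q}_\ell}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\cEnd}{\mathcal{E}nd}\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sT}{\mathsf{T}}

\begin{document}

\title[Base change and Hecke eigensheaves]{Base change and Hecke eigensheaves
in Fargues' program for unramified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an unramified reductive group over a $p$-adic field, with $p$ good
for $G$ (for instance $p\geq 7$). We prove that every irreducible
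$L$-parameter is the Fargues--Scholze parameter of exactly one generic
representation, and that the spectral action on the Whittaker sheaf is fully
faithful over the irreducible locus. This gives, for every irreducible
parameter, a Hecke eigensheaf whose constituents are indexed by the irreducible
representations of its centralizer, extending a theorem of Ansch\"utz and
Le Bras for $\GL_n$. The proof descends from $\GL_n$ along unramified and
tamely ramified extensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a finite extension $E$ of $\Q_p$, with Weil group $W_E$, and a prime
$\ell\neq p$. For a reductive group $G$ over $E$, Fargues \cite{Far}
conjectured that each irreducible parameter
$\varphi\colon W_E\to{}^LG(\Qlbar)$ is the eigenvalue of a Hecke eigensheaf on
$\Bun_G$, with one constituent for each irreducible representation of the
centralizer $S_\varphi$. Fargues and Scholze \cite{FS} later made sheaves on the
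stack of parameters act on sheaves on $\Bun_G$, and attached a semisimple
parameter to every irreducible smooth representation of $G(E)$.

Ansch\"utz and Le Bras \cite[Theorem 1.2]{ALB} used this spectral action to
construct the eigensheaf for $\GL_n$. Their formula makes sense for every
quasi-split $G$ with a Whittaker datum $(U,\psi)$. It reads
\[
 \Aut_\varphi:=k(\varphi)_{\mathrm{reg}}\ast\cW,
\]
where $\cW$ is the Whittaker sheaf and $k(\varphi)_{\mathrm{reg}}$ is the
regular representation of $S_\varphi$, placed at the point $\varphi$. This
object is always an eigensheaf, but it could be zero, or too large. For $\GL_n$
both possibilities are excluded by the cohomology of the Lubin--Tate tower. We
exclude them for all unramified groups, provided that $p$ is \emph{good}. This
means that $p\neq2$ if the root system has a factor not of type $A$, that
$p\neq3$ if it has an exceptional factor, and that $p\neq5$ if it has a factor
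$E_8$. The condition is empty in type $A$, and holds for every group if
$p\geq7$.

\begin{theorem}[cf.\ Section \ref{s:final}]\label{t:A}
Let $G$ be unramified and $p$ good for $G$. Every irreducible parameter
$\varphi$ is the Fargues--Scholze parameter of exactly one $\psi$-generic
irreducible representation of $G(E)$.
\end{theorem}

For basic $b\in B(G)$ we write $j_b$ for the open immersion of the
corresponding stratum of $\Bun_G$, and we identify sheaves on this stratum with
smooth representations of $G_b(E)$.

\begin{theorem}[cf.\ Section \ref{s:final}]\label{t:B}
Let $G$ be unramified and $p$ good for $G$.
\begin{enumerate}
\item The functor $\cG\mapsto\cG\ast\cW$ is fully faithful on quasi-coherent
complexes on the locus of irreducible parameters.
\item For every irreducible $\varphi$, the object $\Aut_\varphi$ is a non-zero
Hecke eigensheaf with eigenvalue $\varphi$, and
\[
 \Aut_\varphi\cong\bigoplus_{\rho\in\mathrm{Irr}(S_\varphi)}
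 \bigl(j_{b_\rho,!}\,\pi_\rho[k_\rho]\bigr)^{\oplus\dim\rho}.
\]
Here $b_\rho$ is basic, $k_\rho\in\Z$, and $\pi_\rho$ is an irreducible
supercuspidal representation of $G_{b_\rho}(E)$ with parameter $\varphi$. The
pairs $(b_\rho,\pi_\rho)$ are pairwise distinct. The trivial representation
$\rho$ gives the representation of Theorem \ref{t:A}, in degree $0$.
\end{enumerate}
\end{theorem}

This is not the whole of Fargues' conjecture. We do not show that the shifts
$k_\rho$ vanish, nor that the $\pi_\rho$ exhaust the representations with
parameter $\varphi$, and we do not treat local function fields. For $\GL_n$
none of these restrictions is needed, by \cite{ALB}. For bad $p$ we obtain the
two theorems only for a class of parameters, cf.\ Remark \ref{r:bad}.

Let us compare with earlier work. For $\GL_n$ the result of \cite{ALB} has been
extended to other parameters and coefficients by Nguyen \cite{Ngu} and Zou
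\cite{Zou}. Hansen and Mann \cite{HM} prove the categorical conjecture for
$\GL_n$, assuming a compatibility with Eisenstein series. For other groups,
\cite{HM} and \cite{Cas} start from a local Langlands correspondence which is
known to agree with that of Fargues--Scholze. Such a comparison is available
for several classical groups by global methods, see \cite{DHKZ} and the
references there. For general groups the closest work is that of Cotner and
Feng \cite{CF1,CF2}, who compare the Fargues--Scholze parameters of Yu's
supercuspidal representations with Kaletha's; see also \cite{Fu} in depth zero.
Yu's construction is exhaustive when $p$ does not divide the order of the Weyl
group \cite{Fin}. We use no construction of supercuspidal representations, and
we allow parameters whose wild inertia lies in no torus. Thus the theorems cover
all irreducible parameters of $E_8$ for $p=7$, of $E_6$ and $E_7$ for $p\geq5$,
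and of unramified spin groups of any rank for $p\geq 3$.

Both theorems say that a certain multiplicity $m(\varphi)$ equals $1$. The
proof has three parts.

In Section \ref{s:unr} we show that $m(\varphi)$ can be computed after an
unramified extension. For this we lift Shintani descent \cite{Shi}, in the
form used by Kottwitz \cite{Kot}, to the categorical trace of the sheaves on
$\Bun_G$ with its Hecke operators. The formalism is that of \cite{BN,GKRV}.

After such an extension, $\varphi$ factors through a Levi subgroup $M$ in which
inertia is irreducible. Section \ref{s:toral} passes from $M$ to $G$. Its
geometric input is a commutation relation between Hecke operators and the Chern
class of the determinant line bundle, a class familiar from Ginzburg's work
\cite{Gin}.

Finally, if $p$ is good, a tamely ramified extension moves the parameter into
a Levi subgroup of type $A$, where the case of $\GL_n$ applies. In Section
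\ref{s:tame} we descend along this extension one prime at a time. We use the
Brauer homomorphism of Treumann and Venkatesh \cite{TV}, which Feng \cite{Fen}
connected with excursion operators, and Scholze's independence of $\ell$
\cite{Sch}. The combination of these two tools is taken from \cite{CF1,CF2}. We
need a variant of Feng's theorem which holds for small $\ell$ and recovers all
excursion operators of the smaller field. We prove it with Steenrod's
construction, in the spirit of \cite{Lon}.

\section{Notation}

\begin{itemize}
\item $\F_q$ is the residue field of $E$, $E_d$ the unramified extension of
degree $d$, $\breve E$ the completed maximal unramified extension, and
$\mathbb C_p$ a completed algebraic closure.
\item $P_E\subset I_E\subset W_E$ are the wild inertia and inertia groups, and
$\Fr$ is a Frobenius lift. We fix $\Qlbar\cong\mathbb C$, hence $\sqrt p$. The
cyclotomic twist is written $(1)$.
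\item $G$ is unramified, $^LG$ is formed with a finite Galois group, and
$G_\scn$ is the simply connected cover of the derived group.
\item $X=X_G$ is the stack of parameters over $\Qlbar$, and
$D(\Bun_G)=D_{\mathrm{lis}}(\Bun_G,\Qlbar)$.
\item A parameter is \emph{irreducible} if it factors through no proper
parabolic subgroup of $^LG$. It then has finite image on $I_E$, and
$\bar S_\varphi=S_\varphi/Z(\hat G)^{W_E}$ is finite. If $G$ is semisimple it
has finite image.
\item A representation of $G(E)$ is identified with its extension by zero to
$\Bun_G$. Thus $\cW=\cInd_{U(E)}^{G(E)}\psi$. An irreducible $\pi$ is
\emph{generic} if $\pi_{U,\psi}\neq0$; this space is then a line.
\end{itemize}

\section{The spectral action and the Whittaker sheaf: recollection}

\subsection{The work of Fargues--Scholze}
We use the following facts.
\begin{enumerate}
\item[(R1)] For $V\in\Rep(({}^LG)^I)$, the Satake sheaf $\cS_V$ defines a
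functor $T_V$ which preserves compact objects and carries an action of
$W_E^I$, functorially in $V$ and $I$. This holds with coefficients in any
$\Z_\ell[\sqrt p]$-algebra. On the Hecke transforms of a compact object, some
open subgroup of $P_E$ acts trivially. Over $\Qlbar$ there is an action $\ast$
of quasi-coherent complexes on $X$ with $T_V=V\ast(-)$. If $G$ has connected
center, the functions on a quasi-compact union of components of the integral
stack of parameters are all excursion functions, and they act by the
corresponding excursion operators \cite[VIII.3, IX.2, IX.5, X.1]{FS}.
\item[(R2)] Fargues--Scholze parameters are compatible with twisting, central
characters, products, Weil restriction, homomorphisms inducing an isomorphism
of adjoint groups, and parabolic induction. For tori and $\GL_n$ they are the
usual semisimple parameters \cite[Theorem I.9.6]{FS}. They do not depend on
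$\ell$ \cite[Theorem 1.1]{Sch}.
\item[(R3)] The component $C\subset X$ of an irreducible parameter consists of
its unramified twists, and is a gerbe over a homogeneous space of the torus of
unramified characters. The objects of the summand $D(\Bun_G)_C$ are supported
on the semistable locus and have supercuspidal stalks \cite[X.2]{FS}.
\end{enumerate}
For compact $\cF$, the complex $\cHom(\cF,\cF')$ on $X$ is defined by
\[
R\Gamma(X,V\otimes\cHom(\cF,\cF'))=R\Hom(\cF,T_V\cF').
\]
If $\cF$ lies over a component $C$ and $\cEnd(\cF)=\cO_C$, then
$\cG\mapsto\cG\ast\cF$ is fully faithful on $C$. We use Bernstein's theory
freely \cite{Ren}, as well as Rodier's isomorphism
$(\Ind_{P}^G\Pi)_{U,\psi}\cong\Pi_{U\cap M,\psi}$ for $P$ opposite to a
standard parabolic with Levi $M$ \cite{Rod1}.

\subsection{Compact approximations of the Whittaker sheaf}\label{s:rodier}
We need Rodier's approximation \cite{Rod2} with some freedom in the choice of
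lattices. Grade $\fg=\mathrm{Lie}\,G$ by the height of roots. Write
$\psi(\exp X)=\psi_0(f(X))$, where $f$ is a linear form factoring through
$\fg_1$, and let $\mathfrak c$ be the largest fractional ideal in
$\ker\psi_0$. Choose lattices $L_i\subset\fg_i$ for $i\leq0$, and put
\[
 L_i=\{X\in\fg_i: f([X,L_{1-i}])\subset\mathfrak c\}\qquad(i>0).
\]
These are lattices because $f$ is regular nilpotent. Let $L=\bigoplus L_i$. For
large $n$,
\[
 J_n=\exp\Bigl(\bigoplus_i p^{n(1-2i)}L_i\Bigr)=J_n^-J_n^+,\qquad
 J_n^+=J_n\cap U(E),
\]
is a group, conjugate to $\exp(p^nL)$ by an element which changes $f$ into
$p^{-2n}f$. By the Campbell--Hausdorff formula, $bu\mapsto f(\log u)$ is a
homomorphism $J_n\to E/\mathfrak c$. Let $\psi_n$ be its composite with
$\psi_0$, let $e_n$ be the associated idempotent, and put
$\cP_n=\cInd_{J_n}^{G(E)}\psi_n$.

\begin{lemma}\label{l:rodier}
For large $n$ the maps $\cP_n\to\cP_{n+1}$ given by $e_ne_{n+1}$ are split
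injective, with colimit $\cW$. For every smooth $\pi$, the space
$\pi_{U,\psi}$ is the increasing union of the $e_n\pi$. On each Bernstein
block both systems are eventually constant.
\end{lemma}
\begin{proof}
We claim that $e_nue_n=0$ for $u\in J^+_{n+1}\smallsetminus J_n^+$. Conjugate
so that $J_n=\exp(p^nL)$. Then $u=\exp X$ with
$X\in p^aL\smallsetminus p^{a+1}L$, where $n-a$ is positive and bounded
independently of $n$. By the definition of $L$ there is
$Y\in p^{2n-a-1}L_{\leq0}$ with $\psi_0(p^{-2n}f([X,Y]))\neq1$. Both
$y=\exp Y$ and $uyu^{-1}$ lie in $J_n$. Brackets of length at least three lie
in $p^{3n-O(1)}L$, so $\psi_n(uyu^{-1})\neq1=\psi_n(y)$. This proves the claim.

As $J^-_{n+1}\subset J_n^-$, it follows that $e_ne_{n+1}e_n$ is a non-zero
multiple of $e_n$. This gives the injectivity statements. The colimits are as
stated because the $J_n^-$ shrink to $1$ and the $J_n^+$ exhaust $U(E)$.
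Finally, if $\pi_M$ is an irreducible supercuspidal representation of a Levi
subgroup, then $\dim e_n\Ind(\pi_M\otimes\chi)$ is at most $1$ and does not
depend on the unramified character $\chi$. So for large $n$ the projective
object $\cP_{n+1}/\cP_n$ has no irreducible quotient in the block of $\pi_M$.
\end{proof}

\subsection{The multiplicity}
Let $\varphi$ be irreducible and let $\pi$ be an irreducible representation of
$G(E)$ with parameter $\varphi$. For large $n$, the semisimplified cohomology of
$\cHom(\cP_n,\pi)$ is a finite-dimensional graded representation $c(\pi)$ of
$\bar S_\varphi$, and
\begin{equation}\label{e:c}
 \dim(V\otimes c(\pi))^{S_\varphi}=\dim H^*(j_1^*T_V\pi)_{U,\psi}.
\end{equation}
All dimensions here are total dimensions. We put
\[
 m(\varphi)=\sum_{\pi\text{ generic with parameter }\varphi}\dim c(\pi)
 \ \in\ \mathbb N\cup\{\infty\}.
\]
Thus $m(\varphi)=1$ if and only if there is exactly one such $\pi$ and $c(\pi)$
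is the trivial representation.

\begin{lemma}\label{l:ff}
Let $C$ be a component of irreducible parameters. If $m=1$ on $C$, then $\cW_C$
is compact and $\cEnd(\cW_C)=\cO_C$.
\end{lemma}
\begin{proof}
The generic representations over $C$ lie in a single supercuspidal block, so
$\cW_C$ is compact. The Bernstein variety of the block maps bijectively to the
coarse space of $C$, equivariantly for twisting, hence isomorphically. So the
fiber of $\cW_C$ at $\varphi$ is the generic representation $\pi$, and the
fiber of $\cEnd(\cW_C)$ is $c(\pi)=\Qlbar$. Hence the unit
$\cO_C\to\cEnd(\cW_C)$ is an isomorphism on all fibers. The isotypic
components of both sides are perfect complexes, so it is an isomorphism.
\end{proof}

Suppose that $G$ is semisimple and simply connected. Then $\Bun_G$ is
connected, $C=BS_\varphi$, and every object of $D(\Bun_G)_C$ is a sum of shifted
irreducible representations of $G(E)$. Let $\deg$ be the formal degree,
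extended additively to the Grothendieck group.

\begin{lemma}\label{l:parity}
In this situation, let $\pi$ be irreducible with parameter $\varphi$ and let
$\rho\in\Rep(S_\varphi)$. Then $\deg(\rho\ast\pi)=\dim\rho\cdot\deg\pi$, and
$\rho\ast\pi$ is concentrated in even degrees.
\end{lemma}
\begin{proof}
By \cite[Theorem 6.5.2]{HKW}, the character of $T_V\pi$ at a strongly regular
elliptic element $g$ is a weighted sum of the values of $\Theta_\pi$ at the
stable conjugates $g'$ of $g$. The weights depend only on the invariant of
$(g,g')$ and add up to $\dim V$. In Harish-Chandra's expansion at the identity,
the term which is homogeneous of degree $0$ is a fixed non-zero multiple of the
formal degree \cite{HC}. Hence $\deg T_V\pi=\dim V\cdot\deg\pi$.

Write $S=S_\varphi$ and let $r$ be its regular representation. The character of
$r$ is a linear combination of restrictions of characters of $\hat G$, so
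$\deg(r\ast\pi)=|S|\deg\pi$. The first assertion follows from
$r\otimes\rho\cong r^{\oplus\dim\rho}$.

Let $\pi_i$ be the distinct constituents of $r\ast\pi$ and $d=(\deg\pi_i)_i$.
Let $N$ be the matrix of total multiplicities of $\pi_j$ in $r\ast\pi_i$, and
$\tilde N$ that of signed multiplicities. Then $N$ is symmetric, $N^2=|S|N$ and
$\tilde Nd=|S|d$. Therefore
$|S|\,\|d\|^2=d^t\tilde Nd\leq d^tNd\leq|S|\,\|d\|^2$. As $d$ has positive
entries, $\tilde N=N$.
\end{proof}

\begin{lemma}\label{l:center}
Let $\varphi$ be an irreducible parameter of $G$, with image $\varphi_\ad$ in
$^L(G_\scn)$.
\begin{enumerate}
\item If $G$ is split of type $A$ with connected center, there is exactly one
generic representation with parameter $\varphi$.
\item If there is exactly one generic representation with parameter $\varphi$,
the same holds for $\varphi_\ad$.
\item If $m(\varphi_\ad)=1$, then $m(\varphi)=1$.
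\end{enumerate}
\end{lemma}
\begin{proof}
(1) The central extension $G\times_{G_\ad}\prod\GL_{n_i}$ of $\prod\GL_{n_i}$ by
the split torus $Z(G)$ is trivial. So $G$ is the quotient of a product of
general linear groups by a split central torus, and (R2) applies.

(2) The restriction to $G_\scn(E)$ of a generic irreducible $\pi$ is
multiplicity free. Its constituents are conjugate under $G(E)$, and exactly one
is $\psi$-generic. This constituent determines $\pi$ up to the group
$\mathfrak X=H^1(W_E,Z(\hat G))$ of characters of $G(E)$ trivial on
$G_\scn(E)$. By the compatibility with central characters, every generic
representation with parameter $\varphi_\ad$ arises in this way. Likewise the
lifts of $\varphi_\ad$ form one $\mathfrak X$-orbit. This proves (2).

(3) By the same remarks, the generic representations with parameter $\varphi$
form one non-empty orbit under the stabilizer $\mathfrak X_\varphi$, a group of
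order $|S_{\varphi_\ad}|/|\bar S_\varphi|$. The length of $\pi|_{G_\scn(E)}$ is
the order of the stabilizer of $\pi$. So the restriction of the sum of these
representations has $|\mathfrak X_\varphi|$ constituents $\pi_i$. All are
conjugate to the generic one $\pi_0$, and have its formal degree. If
$c(\pi_i)\neq0$, then by Lemma \ref{l:ff} $\pi_i$ is a shift of $\rho\ast\pi_0$
for an irreducible $\rho$, and $\dim c(\pi_i)=\dim\rho=1$ by Lemma
\ref{l:parity}.

For $V\in\Rep(\hat G_\ad)$, the functor $T_V$ commutes with pullback to
$\Bun_{G_\scn}$ \cite[IX.6.1]{FS}. Apply \eqref{e:c} for both groups, and take
a linear combination of such $V$ whose character restricts to the delta
function at $1\in S_{\varphi_\ad}$. We get
\[
 \frac{m(\varphi)}{|\bar S_\varphi|}
 =\frac{\sum_i\dim c(\pi_i)}{|S_{\varphi_\ad}|}
 \leq\frac{|\mathfrak X_\varphi|}{|S_{\varphi_\ad}|}
 =\frac1{|\bar S_\varphi|}.\qedhere
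\]
\end{proof}

\section{Eisenstein functors and toral centralizers}\label{s:toral}

In this section $G$ is split. We call a semisimple parameter $x$
\emph{non-singular} if $A=Z_{\hat G}(x(I_E))^\circ$ is a torus centralized by
$x(W_E)$. Since $\fa=\mathrm{Lie}\,A$ contains no non-zero nilpotent element,
the component of $x$ is
\[
 C=[Ax/N].
\]
Here $A$ multiplies the image of Frobenius, and $N$ is the stabilizer of $Ax$ in
$Z_{\hat G}(x(I_E))$. The group $N^\circ=A$ acts trivially on $Ax$. So a complex
$\cG$ on $C$ has a direct summand $\cG^0=\cG^A$, its part of \emph{weight zero}.
Let $M$ be the standard Levi subgroup with dual $\hat M=Z_{\hat G}(A)$, after
conjugating $x$. Then $x$ is an irreducible parameter of $M$, with component
$C_M=[Ax/(N\cap\hat M)]$. For $V\in\Rep(\hat G)$ we view $V^0$ as a vector
bundle on $X$ supported on $C$. Every representation of $\pi_0N$ is a summand of
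some $V^0$.

\subsection{Eisenstein functors in weight zero}
Let $P$ be a parabolic subgroup with Levi $M_1$, and let $\Eis=p_!q^*$ be
defined by $\Bun_G\xleftarrow{p}\Bun_P\xrightarrow{q}\Bun_{M_1}$. To have
excision with $\Qlbar$-coefficients we use here the six functors of \cite{Sch},
base changed along the $\ell$-adic realization. Let
$\iota\colon X_{M_1}\to X_G$ be the map which corresponds to unnormalized
induction.

\begin{lemma}\label{l:eis}
We have $V^0\ast\Eis(\cF)\cong\Eis(\iota^*V^0\ast\cF)$, naturally in $\cF$. The
torus $Z(\hat M_1)^\circ$ acts trivially on $\iota^*V^0$.
\end{lemma}
\begin{proof}
If a parameter of $M_1$ maps to $C$, then $Z(\hat M_1)^\circ$ is conjugate into
$A$. This gives the second assertion.

For $V'\in\Rep(\hat G^I)$, the object $T_{V'}\Eis(\cF)$ is computed on the stack
of modifications $\cE\dashrightarrow\cE'$ together with a $P$-reduction of
$\cE$. Stratify it by the degree of the induced reduction of $\cE'$, as is done
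for $\GL_n$ in \cite[\S5.2]{ALB}. The disjoint union of the strata is the Hecke
stack of $P$. The pushforward of $\cS_{V'}$ from there to the Hecke stack of
$M_1$ is its constant term. Up to a shift, and the cyclotomic twist built into
$\iota$, this is the Satake sheaf of $V'|_{\hat M_1^I}$ \cite[VI.7, IX.7.1]{FS}.
So $T_{V'}\Eis(\cF)$ has a finite $W_E^I$-stable filtration, functorial in $V'$
and $I$. Its graded pieces are shifts of $\Eis((\iota^*V')_n\ast\cF)$, where $n$
is the weight of $2\rho_G-2\rho_{M_1}$, and there is no shift for $n=0$.

We may assume that $\cF$ is compact, so that only finitely many components of
$X$ matter. They form a closed substack of some $[\hat G^k/\hat G]$. As $\hat G$
is linearly reductive, the projector $e$ of $V$ onto $V^0$ is therefore a linear
combination of composites $V\to V'\xrightarrow{w}V'\to V$, with $w\in W_E^I$ and
with outer maps equivariant for the diagonal $\hat G$. Hence $e$ acts on the
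filtered object $T_V\Eis(\cF)$, and it acts by $\iota^*e$ on the graded pieces.
This is zero for $n\neq0$. Inverting $e$ gives the lemma.
\end{proof}

\subsection{A commutation relation}
For sheaves on a space over $(\Div^1)^2$, let
$\Delta_!\colon\Hom(\Delta^*\cF,\Delta^*\cF')\to\Hom(\cF,\cF'(1)[2])$ be the
Gysin map of the diagonal, the twist being taken on the first factor. If
$\alpha$ is defined over all of $(\Div^1)^2$, then
$\Delta_!\Delta^*\alpha=[\Delta]\cup\alpha$.

\begin{proposition}\label{p:kz}
Let $G$ be semisimple and simply connected. There is a $W_E$-equivariant
natural transformation $\eta\colon T_{\hat\fg}\to\mathrm{id}(1)[2]$ such that
for all $V'\in\Rep(\hat G)$ and all $\cF$,
\[
 \eta_{T_{V'}\cF}-T_{V'}(\eta_\cF)=\Delta_!(\alpha)
\]
as $W_E^2$-equivariant maps $T_{\hat\fg\boxtimes V'}\cF\to T_{V'}\cF(1)[2]$. Here
$\alpha\colon\hat\fg\otimes V'\to V'$ is, on each simple factor of $\hat\fg$, a
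non-zero multiple of the action map.
\end{proposition}
\begin{proof}
Let $T\subset B$ be a maximal torus and a Borel subgroup, and let $(\ ,\ )$ be
the Killing form on $X_*(T)$. Consider a bounded part of the local Hecke stack
over $\mathbb C_p$. Schubert varieties are paved by $T$-stable affine spaces, so
its rational $H^1$ vanishes and its rational $H^2$ injects into
$\bigoplus_\lambda H^2(BT)$. There is a class $c\in H^2(\Q_\ell(1))$ whose
restriction to the fixed point $\lambda$ is the Chern class of the character
$(\lambda,-)$. Indeed, on the Witt vector Grassmannian the determinant line
bundle of the adjoint representation \cite{BS} gives such a class, and it
transfers by \cite[VI.6.7]{FS}. By injectivity $c$ is $W_E$-invariant. Since
$H^1=0$ and $W_E$ has cohomological dimension $2$, it descends to $\Div^1$. We
obtain maps $c_V\colon\cS_V\to\cS_V(1)[2]$.

The two-leg sheaf $\cS=\cS_{V\boxtimes V'}$ is a convolution in two ways, so
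$c_V$ induces two maps $\cS\to\cS(1)[2]$. They agree off the diagonal. As $\cS$
is universally locally acyclic, purity shows that their difference is
$\Delta_!\Omega$ for some
$\Omega\in\End(\Delta^*\cS)=\End_{\hat G}(V\otimes V')$.

We compute the diagonal block of $\Omega$ on the product of weight spaces
$V_\lambda\otimes V'_\mu$ by taking constant terms along $B$. On a semi-infinite
orbit, $c$ is pulled back from the fixed point. So on this block the two maps
are the Chern classes of the fiber at the first leg of the line bundle attached
to $(\lambda,-)$, taken before and after the modification $\mu$ at the second
leg. These line bundles differ by $\cO(\Delta)^{\pm(\lambda,\mu)}$. Since
$[\Delta]\neq0$, the block is the scalar $\pm(\lambda,\mu)$, with a fixed sign.

Take $V=\hat\fg$, embed $\hat\fg$ in $V^\vee\otimes V$, and let $\eta$ be the
composite
\[
 T_{\hat\fg}\to T_{V^\vee}T_V\xrightarrow{c_V}T_{V^\vee}T_V(1)[2]
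 \to\mathrm{id}(1)[2].
\]
The outer maps commute with $T_{V'}$ by fusion. So the relation holds with
$\alpha(\xi\otimes-)=\pm\tr_V(\xi\Omega)$. For $\xi\in\mathrm{Lie}\,\hat T$ this
operator acts on $V'_\mu$ by
$\pm\sum_\lambda\dim V_\lambda\cdot\lambda(\xi)(\lambda,\mu)$. On each simple
factor this is a non-zero multiple of $\mu(\xi)$. We conclude by
$\hat G$-equivariance.
\end{proof}

\begin{proposition}\label{p:nocusp}
If the parameter $x$ of a supercuspidal representation $\pi$ of $G(E)$ is
non-singular, then $A$ is central in $\hat G$.
\end{proposition}
\begin{proof}
By (R2) we may assume $G=G_\scn$. Suppose that $A\neq1$. Let $\cB=\cEnd(\pi)$, an
$N$-equivariant algebra over $\cO(Ax)$.

We first show that $\cB^0$ is a finite-dimensional semisimple algebra in degree
$0$. Consider the functor which sends $\cF$ to the supercuspidal part of
$j_1^*\cF$. Its kernel is generated by parabolically induced representations and
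by extensions by zero from non-basic strata. These are of the form $\Eis(\cF')$
for a proper parabolic, with $\cF'$ supported in degree zero, or in the degree
of a Harder--Narasimhan reduction. Conversely, every $\Eis(\cF')$ with $\cF'$ in
such a degree lies in the kernel. So by Lemma \ref{l:eis} the kernel is stable
under $\Rep(\pi_0N)$. This tensor category therefore acts on the quotient, which
is the semisimple derived category of supercuspidal representations. For
$\rho\in\Rep(\pi_0N)$, the complex $R\Hom(\pi,\rho\ast\pi)$ can be computed in
the quotient. Let $r$ be the regular representation of $\pi_0N$. If $\pi[j]$ is
a summand of $r\ast\pi$ there, then $\pi[jn]$ is a summand of
$r^{\otimes n}\ast\pi$, which is a multiple of $r\ast\pi$, for every $n\geq1$.
Hence $j=0$. So $R\End(r\ast\pi)=\cB^0\rtimes\pi_0N$ is semisimple and in degree
$0$, and then so is $\cB^0$.

The bundle $\fa$ on $C$ is a subbundle of $\hat\fg$ on which $W_E$ acts
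trivially. Restrict $\eta$ to it, and project $R\Gamma(W_E,\Qlbar(1))$ to its
one-dimensional $H^1$. This gives a natural transformation
$\kappa_\cF\colon\fa\ast\cF\to\cF[1]$. By Poincar\'e duality on $\Div^1$, the
class $[\Delta]$ has a non-zero component in
$H^1(W_E,\Qlbar(1))\otimes H^1(W_E,\Qlbar)$. So Proposition \ref{p:kz} gives an
equality of $W_E$-equivariant maps
\begin{equation}\label{e:kz}
 \kappa_{T_{V'}\cF}-T_{V'}(\kappa_\cF)=v\cup\alpha|_\fa,
 \qquad 0\neq v\in H^1(W_E,\Qlbar).
\end{equation}
Take $V'$ faithful and $\cF=V'^\vee\ast\pi$. Then
$\cF_1=(V'\otimes V'^\vee)^0\ast\pi$ is a $W_E$-stable summand of $T_{V'}\cF$. We
compute the component $\fa\ast\cF_1\to\cF_1[1]$ of each term of \eqref{e:kz}.

By the first step, $R\End(\cF_1)$ and $R\Hom(\fa\ast\cF_1,\cF_1)$ are in degree
$0$. The image of $\cO(Ax)$ in $\cB^0$ is central, hence reduced, so $W_E$ acts
semisimply on $\cF_1$. Thus $\cF_1=\bigoplus\cF_{1,j}\otimes R_j$, with
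representations $R_j$ of $W_E$ and with trivial action on $\cF_{1,j}$. Each
$\kappa_{\cF_{1,j}}$ lies in a vanishing $\Ext^1$, so the first term is zero by
naturality.

The map $\kappa_\cF$ is a section of $\fa^\vee\otimes\End(V'^\vee)\otimes\cB[1]$.
Only its component in $\cB^0[1]$ contributes to a map between summands of
weight zero, and this component vanishes. So the second term is zero.

The right-hand side is the product of $v$ with a non-zero invariant vector of
the semisimple representation $\Hom(\fa\ast\cF_1,\cF_1)$. It is therefore
non-zero, a contradiction.
\end{proof}

\subsection{Passing from $M$ to $G$}

\begin{corollary}\label{c:levi}
Let $x$ be non-singular. The generic irreducible representations of $G(E)$ with
parameter $x$ are the generic constituents of the $\Ind\,\pi_M$, where $\pi_M$
runs through the generic supercuspidal representations of $M(E)$ with parameter
$x$. If $S_x\subset\hat M$, this is a bijection.
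\end{corollary}
\begin{proof}
Let $(M_1,\pi_1)$ be the cuspidal support of a generic representation with
parameter $x$, with $M_1$ standard and $\pi_1$ generic. The parameter of $\pi_1$
is conjugate to $x$ in $\hat G$, and is non-singular for $M_1$. By Proposition
\ref{p:nocusp} the conjugation carries $Z(\hat M_1)^\circ$ onto $A$, hence
$\hat M_1$ onto $\hat M$. Up to $\hat M$, it is given by a Weyl group element
which sends the simple roots of $M_1$ to those of $M$. The Tits lift of this
element, for a pinning adapted to $\psi$, matches the Whittaker data of $M_1$ and
$M$. So we may take $M_1=M$, with parameter $x$. If two such supports are
conjugate, the Weyl group element is represented in $S_x$, which gives the last
assertion.
\end{proof}

\begin{proposition}\label{p:levi}
Let $G$ be semisimple and simply connected, and let $x$ be non-singular. Assume
that $m=1$ on $C_M$. Then $\cW_C$ is compact and $\cEnd(\cW_C)^0=\cO_C$. If
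$\cG$ is a coherent sheaf of weight zero and finite length on $C$, then
$\cG\ast\cW$ is a bounded complex of representations of $G(E)$ with cohomology
of finite length.
\end{proposition}
\begin{proof}
Let $\cW_M$ be the Whittaker sheaf of $M$ over $C_M$, and let $Q$ be its
normalized induction. It is a progenerator of a Bernstein block. By Corollary
\ref{c:levi} and Lemma \ref{l:rodier}, $\cW_C$ is a summand of a finite power of
$Q$. As $\pi_1(M)$ is torsion free, $V^0\ast\cW_M$ is supported on the trivial
$M$-bundle. So Lemma \ref{l:eis} gives
\[
 V^0\ast Q=\Ind(V^0\ast\cW_M).
\]
Hence $\cG\ast\cW$ is a compact complex of representations with cuspidal support
on $M$ and with finitely many parameters. This gives the last assertion.

Put $\cA=\cEnd(\cW_C)^0$. Then $(V^0\otimes\cA)^N$ is a summand of a power of
\[
 R\Hom(\cW_C,V^0\ast Q)=R\Hom(\cW_M,V^0\ast\cW_M)=\cO(Ax)\otimes V^{N\cap\hat M},
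\]
where we used Rodier's isomorphism and Lemma \ref{l:ff}. So $\cA$ is in degree
$0$ and is a maximal Cohen--Macaulay module over $\cO(Ax)^N$. It is therefore a
vector bundle on $Ax$.

Let $y\in Ax$ be a general point and $\pi_{M,y}$ the corresponding generic
representation. Then $\Ind\,\pi_{M,y}$ is irreducible, and by Corollary
\ref{c:levi} it is the fiber of $\cW_C$ at $y$. The same computation gives
$\dim(V^0\otimes\cA_y)^{N\cap\hat M}=\dim V^{N\cap\hat M}$ for all $V$. Since
$\cA_y$ contains the unit, $\cA_y=\Qlbar$. So $\cA$ is an algebra of rank one,
and $\cA=\cO_C$.
\end{proof}

\section{Unramified base change}\label{s:unr}

In this section $G$ is semisimple and simply connected. Fix $d\geq2$ such that
$E'=E_d$ splits $G$. A prime marks objects attached to $G_{E'}$, and the
additive character of $E'$ is $\psi_0\circ\tr$. The generator $\sigma$ of
$\mathrm{Gal}(E'/E)$ acts on all these objects.

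\subsection{Twisted traces}
For any ring of coefficients and $V=\boxtimes_{i\in I}V_i\in\Rep(({}^LG)^I)$, we
consider the categorical traces
\[
 \sT(V)=H^0\,\mathrm{Tr}(T_V,D_{\mathrm{lis}}(\Bun_G)),\qquad
 \sT'(V)=H^0\,\mathrm{Tr}(\sigma T'_V,D_{\mathrm{lis}}(\Bun'_G)).
\]
We write $\sT$, $\sT'$ if $V=1$. In this case the Harder--Narasimhan
stratification filters the traces by twisted Hochschild complexes of Hecke
algebras. So they lie in degrees $\leq0$, and $\sT$, $\sT'$ commute with change
of coefficients. A compact object $\cF$ has a class $[\cF]\in\sT$, and a compact
$\sigma$-equivariant object has a class in $\sT'$. A finite length representation
$\Pi$ of $G(E)$ defines a linear form $\Theta_\Pi$ on $\sT$, by applying $j_1^*$
and then the character. Its value on $[\cF]$ is the Euler characteristic of
$R\Hom(j_1^*\cF,\Pi)$. Similarly, a finite length representation $\Pi'$ of
$G(E')\rtimes\langle\sigma\rangle$ defines a linear form $\Theta_{\Pi'}$ on
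$\sT'$.

Moving $T_{V_i}$ once around the trace, and commuting it back into place,
defines an automorphism $s_i$ of $\sT(V)$. On $\sT'(V)$ the same construction,
with the isomorphism $T'_{V_i}\sigma\cong\sigma T'_{V_i}$ given by $\Fr$, defines
an automorphism $g_i$. We let words in the elements of $I_E$ and two letters
$\Fr$, $s$ act on the $i$-th leg as follows:
\[
\begin{array}{c|ccc}
 &\tau\in I_E&\Fr&s\\ \hline
 \sT(V)&\tau&\Fr&s_i\\
 \sT'(V)&\tau&g_i&(\Fr')^{-1}g_i^{\,d}
\end{array}
\]
Here $\Fr'=\Fr^d\in W_{E'}$. Given $\hat G$-invariant maps $1\to V\to1$ and a word
for each leg, composition gives an operator on $\sT$ and one on $\sT'$. We call
them \emph{loop operators}. On $\sT$ they include the excursion operators. They
also include the operator $[\cF]\mapsto[T_V\cF]$, which by definition of the
functoriality of traces comes from $V^\vee\boxtimes V$ and the words $(1,s)$.

The same data define a function on the stack of pairs $(\varphi,s)$ with
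$s\in S_\varphi$. A point of the fixed stack $X'^\sigma$ is a pair $(\varphi',g)$,
where $g\in\hat G\rtimes\Fr$ satisfies
$g\varphi'(w)g^{-1}=\varphi'(\Fr\,w\,\Fr^{-1})$. We identify the two stacks by
\begin{equation}\label{e:dict}
 \varphi|_{I_E}=\varphi'|_{I_E},\qquad\varphi(\Fr)=g,\qquad
 s=\varphi'(\Fr')^{-1}g^d.
\end{equation}

\begin{lemma}\label{l:module}
Over $\Qlbar$, the space $\sT'$ is a module over $\cO(X'^\sigma)$, and loop
operators act through their functions. If $\cG$ is a $\sigma$-equivariant perfect
complex, then $[\cG\ast\cF]=\tr(g\,|\,\cG)\cdot[\cF]$.
\end{lemma}
\begin{proof}
This is the formalism of \cite{GKRV}; we may work on a quasi-compact union of
components. The trace of $\sigma\circ(V\otimes-)$ on quasi-coherent complexes on
$X'$ is $R\Gamma(X'^\sigma,V)$, and moving $V_i$ around it is the action of $g$.
The action functor is $\sigma$-equivariant and preserves compact objects. So it
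induces maps $H^0(X'^\sigma,V)\otimes\sT'\to\sT'(V)$ which are natural in the
bundle $V$ and commute with the $g_i$. Apply them to the images of
$1\in\cO(X'^\sigma)$ under the successive steps of a loop operator, and to the
class of $\cG$.
\end{proof}

\subsection{Shintani descent}
Let $\mathcal J$ be a connected perfect pro-algebraic group over $\F_q$ such that
$\mathcal J(\overline\F_q)$ is a bounded open subgroup of $G(\breve E)$,
compatibly with Frobenius. Examples are parahoric subgroups and the groups $J_n$.
By Lang's theorem, the norm gives a bijection from $\sigma$-conjugacy classes in
$\mathcal J(\F_{q^d})$ to conjugacy classes in $\mathcal J(\F_q)$. On each
quotient of finite type it preserves the orders of centralizers. So it gives an
isometry $h'\mapsto h$ between the spaces of locally constant class functions.
Such functions define classes $[h']\in\sT'$ and $[h]\in\sT$ over $\Qlbar$,
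normalized so that the (twisted) character of a representation gives the class
of its compact induction.

Let $\hat\sT$ be the $\ell$-adic completion of $\sT$ over $\Z_\ell[\sqrt p]$,
tensored with $\Qlbar$, and define $\hat\sT'$ likewise. The linear forms
$\Theta$ of integral representations extend to these spaces.

\begin{theorem}\label{t:shintani}
There is an isomorphism $\Sh\colon\hat\sT'\to\hat\sT$ which commutes with all
loop operators and satisfies $\Sh[h']=[h]$.
\end{theorem}
\begin{proof}
We work with torsion coefficients $\Lambda$. All constructions are compatible
with change of $\Lambda$, and we pass to the limit at the end.

\emph{Step 1: the traces as cohomology groups.} By the K\"unneth formula for
$\Bun_G$ \cite[Chapter V]{FS}, the trace of a functor is the compactly supported
cohomology of the restriction of its kernel to the diagonal. The kernel of $T_V$
is a Hecke transform of a sheaf on $\Bun_{G\times G}$, so it is pulled back from
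$\Bun_G^2\times[\ast/W_E^I]$ by \cite[IX.2.3]{FS}. Hence $\sT(V)$, viewed as a
local system on $(\Div^1)^I$, is the degree $0$ pushforward with compact support
of $\cS_V$ from a stack $\mathcal N$. The same holds for $\sT'(V)$ and a stack
$\mathcal N'$.

We describe these stacks after pullback to $(\Spd\breve E)^I$. The curves for
$E$ and $E'$ over a perfectoid space $S$ are $Y_S/\phi$ and $Y_S/\phi^d$, for the
same space $Y_S$, and the legs $y_i$ are divisors in $Y_S$. The stack
$\mathcal N$ classifies $G$-torsors on $Y_S$ with a lift $a$ of $\phi$ and a
commuting automorphism $\gamma$ with poles along $\phi^\Z(y_i)$. The stack
$\mathcal N'$ classifies $G$-torsors with a lift $a'$ of $\phi^d$ and a commuting
lift $a$ of $\phi$ with poles along $\phi^{d\Z}(y_i)$. Away from the legs the two
kinds of data are the same, by the formula
\[
 a'=\gamma^{-1}a^d.
\]
Either stack may be replaced by a convolution version.

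\emph{Step 2: an isomorphism of stacks.} Let $t$ be the logarithmic radius on
$Y_S$, normalized so that $\phi$ adds $1$. Split $I$ into two non-empty parts.
We restrict to the region where the legs $y_1$ of the first part have a common
radius $t_1$, the legs $y_2$ of the second have a common radius $t_2$, and
$t_1\leq t_2\leq t_1+d$. A point of the convolution version of $\mathcal N$ is a
chain of $a$-stable torsors $(\cF_n)_{n\in\Z}$ with $\cF_{n+2}=\gamma\cF_n$. Here
$\cF_0,\cF_1$ differ along $\phi^\Z(y_2)$, and $\cF_1,\cF_2$ differ along
$\phi^\Z(y_1)$.

Locally on $S$ choose $c_i\in(t_i-1,t_i)$, not congruent to $t_1$ or $t_2$ modulo
$\Z$, with $c_1\leq c_2\leq c_1+d$. Let $\cE(c_1,c_2)$ be the $a'$-stable torsor
which equals $\cF_1$ for $c_1<t<c_2$ and $\cF_0$ for $c_2<t<c_1+d$. It does not
depend on the choices, and $a\,\cE(c_1,c_2)=\cE(c_1+1,c_2+1)$. Raising $c_2$ by
$1$ replaces $\cF_0$ by $\cF_1$ at $y_2$, and raising $c_1$ by $1$ replaces
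$\cF_1$ by $\cF_2$ at $y_1$. If $t_2\leq t_1+d-1$ we can raise $c_2$ first, and if
$t_2\geq t_1+1$ we can raise $c_1$ first. On each of these two subregions we get
a map $\theta$ to a convolution version of $\mathcal N'$, compatible with the maps
to the local Hecke stacks and hence with Satake sheaves. On the overlap the legs
$y_1,y_2$ are disjoint in $Y_S/\phi^d$, and the two maps agree.

The map $\theta$ is an isomorphism. Indeed, a point of its target determines,
by applying powers of $a$, torsors $\cE(c_1',c_2')$ indexed by a staircase in
$(c_1,c_2)+\Z^2$. Define $\cF_1$ to be $\cE(c_1',c_2')$ on $c'_1<t<c'_2$, and
$\cF_0$ to be $\cE(c_1',c_2')$ on $c_2'<t<c_1'+d$. Each family of intervals covers
all translates of the legs. Consecutive torsors agree on the intersection of
their intervals. So $\cF_0,\cF_1$ are well defined and $a$-stable, and this
construction is inverse to $\theta$.

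\emph{Step 3: inertia.} The preimages of our two subregions in
$(\Spd\mathbb C_p)^I$ are connected. To see this, write $\mathbb C_p^\flat$ as a
completed union of fields of Laurent series over $\overline\F_q$. Over the first
factor, each preimage is then an inverse limit of products of closed annuli,
possibly of width zero. Our local systems are constant on these preimages, so
$\theta$ induces a single isomorphism $\sT(V)\cong\sT'(V)$. It is
$I_E^I$-equivariant, since $\theta$ is defined over $\breve E$. It can be computed
on the diagonal, where it depends only on the restriction of $V$ to the diagonal
$\hat G$, functorially. For $V=1$ its inverse is $\Sh$.

\emph{Step 4: Frobenius.} Let $y_2$ be the $i$-th leg, and put all other legs at
a point $y$. For $0\leq j\leq d$ let $\theta_j$ be the fiber of $\theta$ at
$(y_1,y_2)=(y,\Fr^jy)$. The sources of the $\theta_j$ are all the same stack, and
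this identification induces the action of $\Fr^j$ on the $i$-th leg of $\sT(V)$.
The maps $\theta_0$ and $\theta_1$ send a chain $(\cF_n)$ to the first three and to
the last three terms of
\[
 \cE(c,c)\dashrightarrow\cE(c,c+1)\dashrightarrow\cE(c+1,c+1)
 \dashrightarrow\cE(c+1,c+2).
\]
So $\theta_1\theta_0^{-1}$ moves the modification $V_i$ around the twisted trace.
Hence $\Fr$ corresponds to $g_i$. Next, $\cE(c,c+d)$ equals $\cF_1$ on
$c<t<c+d$. So once we identify $\Fr^dy$ with $y$ over $E'$, the map $\theta_d$ is
$\theta_0$ applied to the shifted chain $(\cF_{n+1})_n$. The shift induces $s_i$.
Hence $g_i^d=\Fr'\circ\theta s_i\theta^{-1}$. This proves that $\Sh$ commutes with
loop operators.

\emph{Step 5: class functions.} Put $J=\mathcal J(\F_q)$ and
$J'=\mathcal J(\F_{q^d})$. By Lang's theorem, $[J/J]$ and $[J'\sigma/J']$ are both
the stack of commuting pairs $(a,a')\in\mathcal J\phi\times\mathcal J\phi^d$ up to
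conjugation. This identification is the norm, and it is compatible with $\theta$
and the \'etale maps to $\mathcal N$ and $\mathcal N'$. Compact induction is
pushforward along an \'etale map to $\Bun_G$, so on traces it induces the
pushforward along these \'etale maps \cite{BN}. Finally, the natural map
$H^0_c\to H^0$ for $[J/J]$ or $[J'\sigma/J']$ sends the class of a representation
to its character. Its kernel and cokernel are killed by an integer independent
of $\Lambda$. Hence $\Sh[h']=[h]$ after inverting $\ell$.
\end{proof}

\begin{corollary}\label{c:isometry}
Let $\Pi$ and $\Pi'$ be virtual integral representations of finite length of
$G(E)$ and of $G(E')\rtimes\langle\sigma\rangle$. If $\Sh[\Pi']=[\Pi]$, then
\[
 \tr(1\,|\,R\End\,\Pi)=\tr(\sigma\,|\,R\End\,\Pi').
\]
\end{corollary}
\begin{proof}
We use the resolutions of Schneider and Stuhler \cite{SS}, formed with the
Moy--Prasad subgroups of a large integral depth \cite{MS}. Choose a
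$\sigma$-stable alcove in the building of $G(E')$. Its $\sigma$-stable faces
correspond to the faces $\mathfrak f$ of an alcove for $G(E)$, and their
stabilizers are parahoric since $G$ is simply connected. Faces which are not
stable contribute nothing to the twisted class. A stable face contributes with
the sign $(-1)^{\dim\mathfrak f}$, once the action of $\sigma$ on its orientation
is taken into account. Thus
\[
 [\Pi]=\sum_{\mathfrak f}(-1)^{\dim\mathfrak f}[\chi_{\mathfrak f}],\qquad
 [\Pi']=\sum_{\mathfrak f}(-1)^{\dim\mathfrak f}[h'_{\mathfrak f}],
\]
where $\chi_{\mathfrak f}$ and $h'_{\mathfrak f}$ are the character and twisted
character of the invariants under the Moy--Prasad subgroup. Put
$\beta=\sum(-1)^{\dim\mathfrak f}\langle h_{\mathfrak f},\chi_{\mathfrak f}\rangle$.
By Theorem \ref{t:shintani} the left-hand side of the assertion is
$\Theta_\Pi(\Sh[\Pi'])=\beta$. Since the norm is an isometry, the right-hand side
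is $\Theta_{\Pi'}(\Sh^{-1}[\Pi])=\bar\beta$. But $\beta$ is an integer.
\end{proof}

\subsection{The multiplicity as a twisted trace}\label{s:formula}
Let $\varphi$ be irreducible, $F=\varphi(\Fr)$ and $Z=Z_{\hat G}(\varphi(I_E))$.
The group $Z^F=S_\varphi$ is finite. An automorphism of a non-zero semisimple Lie
algebra has a non-zero fixed vector, so $A=Z^\circ$ is a torus. The map $1-F$ is
an isogeny of $A$, whence
\begin{equation}\label{e:order}
 |S_\varphi|=\det(1-F\,|\,\fa)\cdot|(\pi_0Z)^F|.
\end{equation}
Assume that $F^d=1$. Then $\varphi'=\varphi|_{W_{E'}}$ is non-singular, and it is
the point $1$ of its component $C'=[A/Z]$. Let $\cG$ be the skyscraper sheaf at
$\varphi'$ with fiber $\Qlbar[\pi_0Z]$. Conjugation by $F$ makes it
$\mathrm{Gal}(E'/E)$-equivariant.

\begin{proposition}\label{p:formula}
Assume that $\cW'_{C'}$ is compact, and that $\Pi'=\cG\ast\cW'$ is a bounded
complex of representations of $G(E')$ with cohomology of finite length. Let
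$\cA'$ be the fiber of $\cEnd(\cW'_{C'})^0$ at $\varphi'$. Then
$m(\varphi)=\tr(F\,|\,\cA')$.
\end{proposition}
\begin{proof}
For $z\in Z$, the trace of $zF$ on $\Qlbar[\pi_0Z]$ is $|(\pi_0Z)^F|$ if $zF$ is
$Z$-conjugate to $F$, and $0$ otherwise. The pair $(\varphi',F)$ is an isolated
reduced point of $X'^\sigma$, which \eqref{e:dict} matches with $(\varphi,1)$. Let
$\varepsilon$ be its characteristic function. The Koszul resolution and
\eqref{e:order} give $\tr(g\,|\,\cG)=|S_\varphi|\,\varepsilon$.

Take $n$ so large that $\cP'_n$ and $\cW'$ agree over $C'$. By Lemma
\ref{l:module}, $[\Pi']=|S_\varphi|\,\varepsilon[\cP_n']$. On the finitely many
components which matter, $|S_\varphi|\varepsilon$ is the product of two
functions. The first is the idempotent of $\varphi$, an excursion function. The
second is a linear combination of the $\tr(s\,|\,V)$ which restricts to the
character of the regular representation $r$ of $S_\varphi$. The norm takes
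$\psi'_n$ to $\psi_n$. So Theorem \ref{t:shintani} gives
\[
 \Sh[\Pi']=[r\ast\cP_{n,\varphi}],
\]
where $\cP_{n,\varphi}$ is the summand of $\cP_n$ over $\varphi$. It is the sum of
the finitely many generic $\pi$ with parameter $\varphi$ and $e_n\pi\neq0$.

A representation whose parameter has finite image is integral, because the
central character of its cuspidal support has finite order \cite[II.4]{Vig}. So
Corollary \ref{c:isometry} applies. By Lemma \ref{l:parity} its left-hand side is
$|S_\varphi|\dim\cEnd(\cP_{n,\varphi})$. Since $\cG$ has weight zero,
\[
 R\End\,\Pi'=R\Hom\bigl(\cG,\cG\otimes\cEnd(\cW'_{C'})^0\bigr).
\]
By the Koszul resolution, the trace of $\sigma$ on this complex is
\[
 \frac1{|\pi_0Z|}\sum_{z\in\pi_0Z}\tr(zF\,|\,\Qlbar[\pi_0Z])^2\,
 \det(1-zF\,|\,\fa)\,\tr(zF\,|\,\cA')=|S_\varphi|\,\tr(F\,|\,\cA').
\]
Hence $\dim\cEnd(\cP_{n,\varphi})=\tr(F\,|\,\cA')$ for all large $n$. By Lemma
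\ref{l:rodier} the left-hand side increases to $m(\varphi)$.
\end{proof}

\section{Tamely ramified base change}\label{s:tame}

In this section $H$ is a split group with connected center and simply connected
derived group.

\subsection{The Brauer homomorphism}
Let $K'/K$ be a totally ramified cyclic extension of $p$-adic fields of degree
$\ell$, with group $\langle\sigma\rangle$, and let $k=\overline\F_\ell$. Let
$J'\subset H(K')$ be a $\sigma$-stable open pro-$p$ subgroup and $J=J'^\sigma$. The
$\sigma$-stable double cosets of $J'$ correspond to the double cosets of $J$. So
the formula $\br(h)(g)=h(g)^{1/\ell}$ defines a Frobenius-semilinear ring
isomorphism of Hecke algebras \cite{TV}
\[
 \br\colon\hat H^0\bigl(\sigma,\cH_k(H(K'),J')\bigr)\xrightarrow{\sim}\cH_k(H(K),J).
\]

We call an excursion datum $\mathbf f=(V,x,\xi,(\tau_i))$ for $H$ over $K$, with
coefficients in $k$, \emph{elementary} if $V=\boxtimes_iV_i$. Every excursion
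function is a sum of functions of elementary data. Indeed, $\cO(\hat H)$ is a union
of finite-dimensional $\hat H^2$-modules with good filtration. Each of them is the
quotient of a tilting module, that is, of a sum of exterior products of tilting
modules, by a submodule with good filtration. Good filtrations are preserved by
tensor products and by restriction to the diagonal, and they have no higher
cohomology \cite[II.4, II.E]{Jan}. So invariants in $\cO(\hat H)^{\otimes n}$ lift to
invariants in sums of exterior products.

The dual group of $H'=\mathrm{Res}_{K'/K}H$ is $\hat H^\ell$, and $W_K$ permutes
its factors. So an elementary $\mathbf f$ gives a $\sigma$-invariant excursion datum
for $H'$ over $K$,
\[
 N\mathbf f=\bigl(NV,x^{\otimes\ell},\xi^{\otimes\ell},(\tau_i)\bigr),\qquad
 NV=\boxtimes_iV_i^{\boxtimes\ell}.
\]
We write $S_{\mathbf f}$ and $S_{N\mathbf f}$ for the resulting elements of the two
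Hecke algebras.

\begin{theorem}\label{t:brauer}
We have $\br(S_{N\mathbf f})=S_{\mathbf f}$.
\end{theorem}
\begin{proof}
Let $\Sht\to(\Div^1)^I$ be the space of bounded modifications of the trivial
$H$-bundle, together with a $J$-level structure on the modified bundle. The
relative compactly supported cohomology $R\Gamma_c(\Sht,\cS_V)$ is the stalk at
the trivial bundle of the Hecke transform of $k[H(K)/J]$. Define $\Sht'$ likewise
for $H'$ and $J'$. Since $H^1(\sigma,J')$ is trivial, the fixed locus of $\sigma$
in $\Sht'$ is $\Sht$. The complement has a free action and finite cohomological
dimension, so it does not contribute to the Tate construction $(-)^{t\sigma}$;
cf.\ \cite{Fen}. Thus
\begin{equation}\label{e:smith}
 R\Gamma_c(\Sht',\cS_{NV})^{t\sigma}\cong R\Gamma_c(\Sht,\Psi_V),\qquad
 \Psi_V=(\cS_{NV}|_{\Gr_H})^{t\sigma}.
\end{equation}

To compute $\Psi_V$ we use the Tate diagonal \cite[III.1, IV.1]{NS}. It gives a map
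of $E_\infty$-rings $k\to k^{t\sigma}$ which is the Frobenius on $\pi_0$. It also
gives a natural map $\cS\otimes_kk^{t\sigma}\to(\cS^{\otimes\ell})^{t\sigma}$,
compatible with tensor products. This is an isomorphism for perfect complexes
$\cS$, since both sides are exact in $\cS$, and hence for Satake sheaves, as we see
on stalks. We regard all Tate constructions as $k$-modules through the above ring
map. Each $\pi_nk^{t\sigma}$ is then a line, so
$(\cS^{\otimes\ell})^{t\sigma}\cong\bigoplus_{n\in\Z}\cS[n]$.

Locally on $(\Div^1)^I$, the covering of curves attached to $K'/K$ splits along the
legs. A splitting identifies $\cS_{NV}|_{\Gr_H}$ with $\cS_V^{\otimes\ell}$. So it
identifies the relative perverse cohomology ${}^pH^0\Psi_V$ with $\cS_V$, naturally
in $V$ and compatibly with fusion. We claim that this identification does not
depend on the splitting. This can be checked away from the diagonals
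\cite[VI.9]{FS}, where everything is an exterior product. So we may assume that there
is one leg. A change of splitting then acts on $\cS_V^{\otimes\ell}$ by a power of
$\sigma$. This acts trivially on the Tate cohomology of
$R\Gamma(\Gr_H,\cS_V^{\otimes\ell})$, hence on its graded piece $H^*(\Gr_H,\cS_V)$.
The claim follows since the fiber functor is faithful.

We therefore have global maps
$\Psi_V\leftarrow{}^p\tau^{\leq0}\Psi_V\to\cS_V$. Apply $H^0_c(\Sht,-)$. We get
maps of $W_K^I$-modules, compatible with fusion and with the creation and
annihilation maps. For $V=1$ both are isomorphisms, and together with
\eqref{e:smith} they give the map
\[
 k[H(K)/J]\to\hat H^0(\sigma,k[H(K')/J']),\qquad
 \textstyle\sum a_gg\mapsto\sum a_g^\ell g.
\]
This map therefore intertwines $S_{\mathbf f}$ and $S_{N\mathbf f}$.
\end{proof}

\subsection{Descent from type $A$}

\begin{theorem}\label{t:tame}
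Let $\varphi\colon W_E\to\hat H$ have finite image. Assume that
$D=Z_{\hat H}(\varphi(P_E))$ is the center of a Levi subgroup $\hat L$ of type $A$,
and that $\varphi(\Fr)\in D$. Then exactly one generic irreducible representation
of $H(E)$ has parameter $\varphi$.
\end{theorem}
\begin{proof}
The group $D$ is a torus, as $H$ has simply connected derived group. The action of
$W_E$ on $D$ cuts out a cyclic, totally and tamely ramified extension $\tilde E/E$.
Let $T$ be the $E$-torus dual to $D$. For $E\subset K\subset\tilde E$, let $Y_K$ be
the quotient of $T(K)$ by its maximal pro-$p$ subgroup.

The parameters of $W_K$ which agree with $\varphi$ on $P_E$ are the $c\varphi$, for
cocycles $c\colon W_K/P_E\to D$. By the correspondence for tori, their conjugacy
classes are the characters $x$ of $Y_K$. They are non-singular, with
$A=(D^{W_K})^\circ$. Let $M_K$ be the Levi subgroup of Section \ref{s:toral}. We
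consider the statement
\begin{itemize}
\item[$(A_K)$] Every character $x$ of $Y_K$ is the parameter of exactly one generic
irreducible representation of $H(K)$.
\end{itemize}
By (R2) it does not depend on $\ell$, so we are free to vary $\ell\neq p$.

Let $\Lambda$ be the ring of integers in a large finite extension of
$W(k)[1/\ell]$, and conjugate $\varphi$ into $\hat H(\Lambda)$. Over $\Lambda$ the
conjugacy class of $\varphi|_{P_E}$ is open and closed, and its centralizer is still
a torus \cite{DHKM}. So the class defines an idempotent $e$ on the integral stack of
parameters of $W_K$, and the ring of functions on the corresponding summand is
$\Lambda[Y_K]$.

Choose Galois stable lattices over $\tilde E$ in Section \ref{s:rodier}, with the
character $\psi_0\circ\tr_{\tilde E/E}$. As $\tilde E/K$ is tame, their invariants
are lattices of the same kind over $K$, for $\psi_0\circ\tr_{K/E}$. Let $\cH_{K,n}$
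be the Hecke algebra of $(H(K),J_n,\psi_n)$ over $\Lambda$. By (R1) we have ring maps
\[
 u_{K,n}\colon\Lambda[Y_K]\to e\cH_{K,n}.
\]
We consider the statement
\begin{itemize}
\item[$(B_{K,\ell})$] For all large $n$, the map $u_{K,n}\otimes k$ is an isomorphism.
\end{itemize}

\emph{Step 1: $(A_{\tilde E})$ holds.} Here $\hat M_{\tilde E}=\hat L$. Apply Lemma
\ref{l:center}(1) and Corollary \ref{c:levi}.

\emph{Step 2: if $\ell\nmid[\tilde E:K]$, then $(A_K)$ implies $(B_{K,\ell})$.} By
Corollary \ref{c:levi}, the generic representation with parameter $x$ is a constituent
of $\Ind\,\pi_x$, for a generic supercuspidal representation $\pi_x$ of $M_K(K)$ with
parameter $x$. These lie in finitely many blocks. So for large $n$, every
$h\in e\cH_{K,n}$ acts on the line $e_n\Ind\,\pi_x$ by a scalar $\hat h(x)$. By Lemma
\ref{l:rodier} these lines are all the simple modules in characteristic $0$. So
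$\hat h$ determines $h$, and it suffices to show that $\hat h\in\Lambda[Y_K]$.

Let $Y$ be the quotient of $(M_K/M_{K,\mathrm{der}})(K)$ by its maximal pro-$p$
subgroup. The torus $M_K/M_{K,\mathrm{der}}$ is the maximal split quotient of $T_K$.
Since $\ell\nmid[\tilde E:K]$, the map $Y_K\to Y$ has finite kernel and cokernel of
order prime to $\ell$. Hence for finitely many characters $x_j$ of finite order, the
maps $\chi\mapsto x_j\chi$ from $\Spec\Lambda[Y]$ form a finite \'etale cover of
$\Spec\Lambda[Y_K]$. After enlarging $\Lambda$, each $\pi_{x_j}$ has a stable
lattice $\pi_j^\circ$. The element $h$ acts on the invertible $\Lambda[Y]$-module
$e_n\Ind(\pi_j^\circ\otimes\Lambda[Y])$. So the pullback of $\hat h$ to the cover is
an integral regular function, and by descent so is $\hat h$.

\emph{Step 3: if $[K':K]=\ell$, then $(B_{K',\ell})$ implies $(B_{K,\ell})$.} We have
$Y_K=Y_{K'}^\sigma$, so $\hat H^0(\sigma,k[Y_{K'}])=k[Y_K]$. The inclusion
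$Y_K\subset Y_{K'}$ is dual to corestriction of cocycles.

Let $\mathbf f$ be elementary. Expand it in bases of the $V_i$ which consist of weight
vectors for $D$. This writes its function on the summand $e$ as $\sum_ma_my_m$, where
$m$ runs through tuples of basis vectors, $a_m\in k$, and $y_m\in Y_K$ whenever
$a_m\neq0$. By Shapiro's lemma, a parameter of $H'$ in the summand $e$ has the form
$\tau\mapsto(c_j(\tau)\varphi(\tau))_{j\in\Z/\ell}\rtimes\tau$, where $(c_j)$ is a
cocycle with values in $D^\ell$, and corestriction sends $(c_j)$ to $\prod_jc_j$.
The same expansion writes the function of $N\mathbf f$ as a sum over
$(m_j)_{j\in\Z/\ell}$, whose terms $\sigma$ permutes by shifting $j$. The free orbits
vanish in $\hat H^0$. The term $(m,\dots,m)$ is $a_m^\ell\,y_m(\prod_jc_j)$. So the
class of $N\mathbf f$ in $k[Y_K]$ is $\sum_ma_m^\ell y_m$.

We also have $\br(e)=e$. To see this, bound the ramification, and write $e$ as a sum
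of functions of elementary data $\mathbf f$ with all $\tau_i\in P_E$. The function of
$N\mathbf f$ depends only on the conjugacy class of the restriction to $P_E$. At a
$\sigma$-fixed class it is the $\ell$-th power of the function of $\mathbf f$. The
other classes do not contribute to $\hat H^0$. So $\sum N\mathbf f=e^\ell=e$ in
$\hat H^0$, and Theorem \ref{t:brauer} applies.

Finally $\br(e_n)=e_n$, because the character $\psi_n$ over $K'$ restricts to the
$\ell$-th power of the one over $K$. By Theorem \ref{t:brauer}, $u_{K,n}\otimes k$ is
therefore the composite
\[
 k[Y_K]\xrightarrow{ay\,\mapsto\,a^\ell y}\hat H^0(\sigma,k[Y_{K'}])
 \xrightarrow{u_{K',n}}\hat H^0(\sigma,e\cH_{K',n}\otimes k)
 \xrightarrow{\br}e\cH_{K,n}\otimes k.
\]
All three maps are bijective.

\emph{Step 4: $(B_{K,\ell})$ implies $(A_K)$.} Both algebras are $\Lambda$-flat, so
$u_{K,n}$ is an isomorphism on $\ell$-adic completions. Let $x$ have finite order. It
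extends uniquely to an integral character of $e\cH_{K,n}$. This character gives an
irreducible $\pi$ with parameter $x$ and $e_n\pi\neq0$, which is generic by Lemma
\ref{l:rodier}. Conversely, any two generic representations with parameter $x$ are
integral, so for large $n$ they give this same character and are isomorphic. A general
$x$ is the twist of a character of finite order by an unramified character of
$M_K(K)$. Since $S_x\subset D\subset\hat M_K$, the bijection of Corollary
\ref{c:levi} reduces us to the case of finite order.

To conclude, choose a tower $\tilde E=K_0\supset K_1\supset\dots\supset K_r=E$ in which
$[K_{i-1}:K_i]$ is a power of a prime $\ell_i$, the $\ell_i$ being distinct. Steps 2, 3
and 4 give
\[
 (A_{K_{i-1}})\Rightarrow(B_{K_{i-1},\ell_i})\Rightarrow(B_{K_i,\ell_i})
 \Rightarrow(A_{K_i}).
\]
By Step 1, $(A_E)$ follows.
\end{proof}

\section{Application to Fargues' conjecture in the irreducible case}\label{s:final}

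\subsection{Good primes}
The hypothesis on $p$ is used only in this subsection and the next.

\begin{lemma}\label{l:good}
Let $\hat H$ be a connected reductive group over $\Qlbar$ with simply connected
derived group, for which $p$ is good. Let $Q\subset\hat H$ be a finite $p$-group such
that $Z_{\hat H}(Q)^\circ$ is a torus. Then $Z_{\hat H}(Q)$ is the center of a Levi
subgroup of type $A$.
\end{lemma}
\begin{proof}
Suppose that the derived group has a simple factor $\hat H_1$ not of type $A$. Its
center has order prime to $p$. So the image of $Q$ in its adjoint group lifts uniquely
to a $p$-subgroup of $\hat H_1$, which is non-trivial since $\hat H_1$ does not
centralize $Q$. Let $t\neq1$ be central in this lift. The centralizer of $t$ is connected
\cite{Ste}. It is a proper Levi subgroup, because only bad primes occur in the torsion
of the quotient of the root lattice by the span of a closed subsystem. It contains $Q$,
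and it contains $Z_{\hat H}(Q)$ by uniqueness of the lift. Levi subgroups inherit the
hypotheses.

By induction we may thus assume that the derived group is $\prod\mathrm{SL}_{n_i}$. The
preimage in $\GL_{n_i}$ of the image of $Q$ in $\mathrm{PGL}_{n_i}$ acts semisimply on
the standard representation, without multiplicities. The stabilizer of these
decompositions into irreducibles is the required Levi subgroup.
\end{proof}

\subsection{Parameters which are irreducible on inertia}

\begin{proposition}\label{p:inertial}
Let $G$ be split, semisimple and simply connected, with $p$ good. Let $\varphi$ be a
parameter with finite image such that $\varphi(\Fr)=1$ and
$Z=Z_{\hat G}(\varphi(I_E))$ is finite. Then $m(\varphi)=1$.
\end{proposition}
\begin{proof}
For $z\in Z$, let $\varphi_z$ agree with $\varphi$ on $I_E$ and send $\Fr$ to $z$. We
first show that exactly one generic representation has parameter $\varphi_z$. We may
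assume that $G$ is simple. In type $A$, apply Lemma \ref{l:center}(1) and (2) to
$\GL_n$.

Otherwise, write $G$ as the derived group of a split group $H$ with connected center.
By Tate's theorem, $\varphi_z$ lifts to a parameter $\tilde\varphi$ of $H$ with finite
image. Let $D$ be the centralizer of $\tilde\varphi(P_E)$. The fixed vectors of a
generator of tame inertia in $\mathrm{Lie}\,D$ are central in $\mathrm{Lie}\,\hat H$,
so $D^\circ$ is a torus. By Lemma \ref{l:good}, $D$ is the center of a Levi subgroup of
type $A$. The commutator with $\tilde\varphi(\Fr)$ is a homomorphism from $P_E$ to the
center of $\hat H_{\mathrm{der}}$, which has order prime to $p$. So
$\tilde\varphi(\Fr)\in D$. Now apply Theorem \ref{t:tame} and Lemma \ref{l:center}(2).

Let $d\geq2$ be a multiple of $|Z|$. All the $\varphi_z$ have the same restriction
$\varphi'$ to $W_{E_d}$, and it is irreducible. By what we have just proved, applied over
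$E_d$, the object $\cW'_{C'}$ is a single irreducible representation. By (R3),
Proposition \ref{p:formula} applies to each $\varphi_z$. The algebra $\cA'$ does not
depend on $z$, and $\cA'^Z$ is spanned by the unit. Let $F$ be its automorphism attached
to $\varphi$; the one attached to $\varphi_z$ is $zF$. Then
\[
 \frac1{|Z|}\sum_{z\in Z}m(\varphi_z)=\frac1{|Z|}\sum_{z\in Z}\tr(zF\,|\,\cA')
 =\tr(F\,|\,\cA'^Z)=1.
\]
Each $m(\varphi_z)$ is at least $1$, so all of them equal $1$.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{t:main}
Let $G$ be unramified and $p$ good for $G$. Then $m(\varphi)=1$ for every irreducible
parameter $\varphi$.
\end{theorem}
\begin{proof}
By Lemma \ref{l:center}(3) we may assume that $G=G_\scn$. Choose $E'=E_d$ as in Section
\ref{s:formula}, and let $M\subset G_{E'}$ be the Levi subgroup attached to the
non-singular parameter $\varphi'$. The prime $p$ is good for $M$. All points of $C_M$
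have the same image in the dual group of $M_\scn$, and this image satisfies the
hypotheses of Proposition \ref{p:inertial}. By Lemma \ref{l:center}(3), $m=1$ on $C_M$.
By Proposition \ref{p:levi}, the hypotheses of Proposition \ref{p:formula} hold, and
$\cA'$ is the line spanned by the unit. Hence $m(\varphi)=1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:A} and \ref{t:B}]
Theorem \ref{t:A} is contained in Theorem \ref{t:main}, and Theorem \ref{t:B}(1) follows
from it by Lemma \ref{l:ff}.

The sheaf $k(\varphi)_{\mathrm{reg}}$ is the pushforward of the structure sheaf along the
point $\varphi$. As in \cite{ALB}, the projection formula shows that $\Aut_\varphi$ is a
Hecke eigensheaf with eigenvalue $\varphi$. View each $\rho\in\mathrm{Irr}(S_\varphi)$ as
a coherent sheaf supported at $\varphi$; it is perfect because the component is smooth.
Then $k(\varphi)_{\mathrm{reg}}=\bigoplus_\rho\rho^{\oplus\dim\rho}$.

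By (R3), the compact object $\rho\ast\cW$ is a complex of supercuspidal representations
on basic strata. Its cohomology has finite length, and its constituents have parameter
$\varphi$. By full faithfulness it has only scalar endomorphisms and no negative
self-extensions. In particular it lies in one block. A supercuspidal block is the
category of modules over an Azumaya algebra, so all constituents are isomorphic to one
representation $\pi_\rho$. There is then a non-zero map from the highest cohomology group
to the lowest, so the complex is concentrated in one degree. As its endomorphisms are
scalars, it is irreducible. Thus $\rho\ast\cW=j_{b_\rho,!}\pi_\rho[k_\rho]$.

By full faithfulness again, distinct $\rho$ give objects which are not shifts of each
other. For trivial $\rho$ we get the fiber of $\cW$ at $\varphi$, which is the generic
representation by the proof of Lemma \ref{l:ff}.
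\end{proof}

\begin{remark}\label{r:bad}
The proof uses only that $p$ is good for the Levi subgroup $M$. So for arbitrary $p$,
both theorems hold on the components of those irreducible $\varphi$ for which $p$ is good
for a minimal Levi subgroup of $\hat G$ containing $\varphi(I_E)$. This includes all
irreducible tame parameters, and all irreducible parameters whose inertia lies in a Levi
subgroup of type $A$. For the remaining ones our method would need descent along wildly
ramified extensions, which neither Section \ref{s:unr} nor Section \ref{s:tame} provides.
\end{remark}

\end{document}
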